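\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ass}[thm]{Assumption}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\ph}{\varphi}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Hess}{Hess}

\begin{document}
\title{Uniqueness of the aeroacoustic inverse source problem\\ in an arbitrary smooth subsonic flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the recovery of the power of an uncorrelated acoustic source from correlations of the field at one frequency. We prove that the correlations on any open set determine the source power in every known smooth subsonic flow, in every dimension $d\ge2$, with arbitrary walls and obstacles. The power may be a measure or a compactly supported distribution. The proof applies to all scalar second order elliptic operators with smooth coefficients and real principal part. It also shows that products of solutions of such equations are complete, without the analyticity or geometric structure required so far.
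\end{abstract}

\section{Introduction}
A microphone array in a wind tunnel records random pressure fluctuations, and their correlations are used to map the power of the sound sources. Hohage, Raumer and Spehr \cite{HRS} proved that exact correlation data at a single frequency determine a bounded, compactly supported source power function. Their medium is a uniform subsonic flow filling $\R^2$ or $\R^3$, and the complement of the source region is connected. They proposed the extension to waveguides, obstacles and inhomogeneous media as a problem for future work.

The problem for a medium at rest goes back to Devaney \cite{Dev}. Logarithmic stability was shown by Li and Liang \cite{LL}, also in inhomogeneous isotropic media, and sharpened in the homogeneous case by Mickan and Hohage \cite{MH}. Hohage and Liu \cite{HL} treat obstacles in a homogeneous medium. Qiu, Xu and Zhao \cite{QXZ} allow a nontrapping sound speed but use an interval of frequencies. In these works the principal part of the equation is conformally flat. A non-uniform flow destroys this property, and in three dimensions the usual exponential solutions are then unavailable.

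Uniqueness amounts to the completeness of products of solutions, that is, to the linearized Calder\'on problem for a potential on a Riemannian manifold. Completeness is known, for example, for Euclidean domains with local data \cite{DKSjU}, for surfaces \cite{GT}, and for certain conformal products \cite{DKSaU}. The result closest to ours is due to Busch, Liimatainen and Uhlmann \cite{BLU}, who prove it for formally self-adjoint operators with real analytic coefficients. The nonlinear problem for smooth metrics at zero frequency was recently solved in a preprint by OpenAI \cite{OAI}. As noted in \cite{BLU}, that result does not appear to imply completeness of products.

The aim of this paper is to prove uniqueness for every smooth background (Theorem \ref{thm:main}). We need no analyticity, self-adjointness, smallness or nontrapping condition, and no condition on the position of the sources relative to the walls or to the array.

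The outline of the argument is taken from \cite{OAI}. A kernel solving one equation in each variable is continued from a cross. It yields a transfer operator between local solutions, which is estimated on neighbourhoods whose radii shrink to zero on an open set. The central estimate in \cite{OAI} is based on spherical harmonics. We use instead the $L^2$ method of H\"ormander \cite{Hor65} on the product of a negatively curved manifold with itself, where the squared distance is convex. No result of \cite{OAI} or \cite{BLU} is used.

Section \ref{sec:fwd} describes the forward problem, and Section \ref{sec:uniq} contains the uniqueness proof. Section \ref{sec:cons} draws consequences for reconstruction methods and for products of solutions, and Section \ref{sec:concl} concludes. The weighted estimate is proved in the appendix.

\section{The forward problem}\label{sec:fwd}
The geometrical setup consists of
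\begin{itemize}
\item a dimension $d\ge2$,
\item a connected open set $\D\subset\R^d$ (fluid region), bounded or not, with arbitrary boundary,
\item a nonempty open set $\M\subset\D$ (measurement region).
\end{itemize}
A standard scalar model \cite{Pie} for sound of frequency $\omega$ in a flow with velocity $\mathbf u$, density $\varrho$ and sound speed $c_s$ is
\[
Lp:=\varrho^{-1}\nabla\cdot(\varrho\nabla p)-(\mathbf u\cdot\nabla-i\omega)\,c_s^{-2}\,(\mathbf u\cdot\nabla-i\omega)p=-Q .
\]
For constant coefficients this is the convected Helmholtz equation of \cite{HRS}. The principal coefficients form the matrix $I-c_s^{-2}\mathbf u\mathbf u^\top$, which is positive definite exactly where the flow is subsonic. We use only the following properties.

\begin{ass}[Background]\label{as:back}
The operator has the form $L=\Delta_h+b\cdot\nabla+V$, with a smooth Riemannian metric $h$ and smooth complex coefficients $b,V$ in $\D$. A continuous linear operator $\G:C_c^\infty(\D)\to\mathcal D'(\D)$ is given such that $L\G f=\G Lf=-f$ for all $f\in C_c^\infty(\D)$.
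\end{ass}

Boundary and radiation conditions enter only through the choice of the Green's operator $\G$. Its adjoint satisfies $L^*\G^*f=\G^*L^*f=-f$, so by ellipticity it maps $C_c^\infty(\D)$ continuously into $C^\infty(\D)$. For an uncorrelated source of power $q$, the covariance $\mathcal C(q)=\G M_q\G^*$ of the measured field is the form
\begin{equation}\label{eq:fwd}
\mathcal C(q)(f_1,f_2)=\big\langle q,\ \G^*f_1\,\overline{\G^*f_2}\big\rangle,\qquad f_1,f_2\in C_c^\infty(\M).
\end{equation}
Here $\langle\cdot,\cdot\rangle$ is the bilinear pairing of distributions and functions.

It costs nothing to allow two different equations. Let
\begin{equation}\label{eq:P}
P_j=\Delta_h+b_j\cdot\nabla+V_j,\qquad j=1,2,
\end{equation}
have smooth complex $b_j,V_j$ and the same metric. Let $R_j:C_c^\infty(\D)\to C^\infty(\D)$ be continuous linear maps with $R_jP_jf=f$. The case \eqref{eq:fwd} is $P_1=L^*$, $R_1=-\G^*$, with $P_2,R_2$ their complex conjugates.

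We call $q$ \emph{admissible} if it is the sum of a compactly supported distribution and a locally finite complex measure $\mu$ with $\int|R_jf|^2\,d|\mu|<\infty$ for all $f\in C_c^\infty(\D)$ and $j=1,2$. For a nonnegative power in \eqref{eq:fwd}, the last condition just says that the random field has finite variance. By the closed graph and kernel theorems,
\[
\langle c_q,f_1\otimes f_2\rangle:=\langle q,R_1f_1\,R_2f_2\rangle
\]
defines a distribution $c_q$ on $\D\times\D$.

\paragraph{Notation:} On a product, operators with index $1$ act in the first variable $x$ and those with index $2$ in the second variable $y$. The transpose of $P_j$ is $P_j^t$, and $q\delta$ is the distribution $U\mapsto\langle q,U|_{x=y}\rangle$.

\begin{prop}[Equations for the covariance]\label{prop:cov}
We have $P_1^tP_2^tc_q=q\delta$. Moreover, $P_1^tc_q=0$ where $x\notin\supp q$, and $P_2^tc_q=0$ where $y\notin\supp q$.
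\end{prop}
\begin{proof}
Use $\langle P_1^tc_q,f_1\otimes f_2\rangle=\langle q,f_1R_2f_2\rangle$ and the analogous formula for $P_2^t$.
\end{proof}

Nothing changes if $\D$ is a connected manifold. We use this in Section \ref{sec:cons}.

\section{Uniqueness result for the inverse problem}\label{sec:uniq}
We prepare the uniqueness theorem by four propositions. Throughout we use interior regularity and unique continuation for operators of the form \eqref{eq:P}. Both also apply to $P_1+P_2$, which is elliptic on the product.

\begin{ass}[Negative curvature]\label{as:neg}
The $d$-dimensional Riemannian manifold $X$ is complete and simply connected. There are a smooth function $\kappa:X\to(0,1]$, a smooth vector field $v$ and constants $M_0,M_1,\dots$ such that all sectional curvatures are at most $-\kappa^2$ and
\[
|\nabla^l\mathrm{Rm}|\le M_l\kappa^{1+l/2}\quad(l\ge0),\qquad|\nabla\kappa^{-1/2}|\le M_0,\qquad|v|\le M_0\kappa,\qquad\dv v\ge\kappa^2 .
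\]
\end{ass}
Let $r=r(x,y)$ denote the distance in $X$. The second bound and $\kappa\le1$ give
\begin{equation}\label{eq:slow}
\kappa(x)\le(1+M_0r)^2\kappa(y)\qquad\text{for all }x,y\in X.
\end{equation}

\begin{prop}[Weighted solvability]\label{prop:solve}
Under Assumption \ref{as:neg} there is $\varepsilon>0$, depending only on $d$ and $(M_l)$, with the following property. Let $P_1,P_2$ be operators \eqref{eq:P} for the metric of $X$ with
\[
|b_j|\le\varepsilon\kappa,\qquad|V_j|+|\dv b_j|\le M\kappa .
\]
Then there are $\tau$ and $C$, depending only on $d$, $(M_l)$ and $M$, such that the following holds for $\ph=\tau e^{r^2/2}$. For every $F\in C^\infty(X\times X)$ with $P_1F=0$ and $\kappa(y)^{-1}e^{-\ph}F\in L^2$ there is $U\in C^\infty(X\times X)$ with
\[
P_1U=0,\qquad P_2U=F,\qquad\norm{e^{-\ph}U}_{L^2}\le C\norm{\kappa(y)^{-1}e^{-\ph}F}_{L^2}.
\]
\end{prop}
\begin{proof}
See Appendix \ref{app}.
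\end{proof}

We apply this to conformal metrics that blow up outside a ball. Put $\psi(x)=|x|^2$.

\begin{prop}[Support theorem]\label{prop:supp}
Let $X=\{\psi<4\}$, and let $h$ be a smooth metric on $\R^d$ with $\Hess_h\psi\ge h$ on $\overline X$. There is $\varepsilon=\varepsilon(h)>0$ with the following property. Let $P_1,P_2$ be operators \eqref{eq:P} on $\R^d$ with $|b_j|\le\varepsilon$, and let $B_0=\{\psi\le s_0\}$ with $0<s_0<1$. If $q\in\mathcal E'(X)$ and $k_1,k_2,k_3\in\mathcal E'(X\times X)$ satisfy
\begin{equation}\label{eq:prim}
P_1^tk_1+P_2^tk_2=q\delta+k_3,\qquad\supp k_3\subset B_0\times B_0,
\end{equation}
then $\supp q\subset B_0$.
\end{prop}
\begin{proof}
Fix $s_0<s_1<s_2<1$ and put $O=\{s_2<\psi<4\}$. It suffices to show that $q=0$ in $O$.

\emph{Step 1: a family of metrics.} Choose a smooth convex function $\Theta$ on $\R$ that equals $-2\log(-s)$ for $s\le-1$ and is affine for $s\ge0$. For $t\ge1$ and a constant $\Lambda>0$ set
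\[
\sigma=\Lambda\psi-2\log(1-\psi/4)+\big[\Theta(t(\psi-s_1))+2\log t\big],\qquad\kappa=e^{-\sigma},\qquad h_t=\kappa^{-2}h .
\]
Each of the three terms of $\sigma$ is a nonnegative, increasing, convex function $f$ of $\psi\in[0,4)$ with $|f^{(l)}|\le C_le^{lf/2}$ for $l\ge1$. Hence, uniformly in $t$ and $s_1$,
\begin{equation}\label{eq:sigma}
\Hess_h\sigma\ge\Lambda h,\qquad|\partial^\alpha\sigma|\le C_\alpha\kappa^{-|\alpha|/2}\quad(|\alpha|\ge1).
\end{equation}
The second term makes $(X,h_t)$ complete. For $h$-orthonormal $e_1,e_2$, the sectional curvature of $h_t$ is
\[
\kappa^2\Big(K_h(e_1,e_2)-\sum_{i=1,2}\Hess_h\sigma(e_i,e_i)+\sum_{i=1,2}(e_i\sigma)^2-|\nabla\sigma|_h^2\Big)\le\kappa^2(\sup K_h-2\Lambda).
\]
We fix $\Lambda=\Lambda(h)$ so that this is at most $-\kappa^2$.

By \eqref{eq:sigma}, the $l$-th covariant derivative of the curvature of $h_t$, as a $(1,3+l)$-tensor, has components $O(\kappa^{-1-l/2})$. Its $h_t$-norm is therefore $O(\kappa^{1+l/2})$. Likewise $|\nabla\kappa^{-1/2}|_{h_t}\le C$. The field $v=d^{-1}\kappa^2\nabla_h\psi$ satisfies $|v|_{h_t}\le C\kappa$ and
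\[
\dv_{h_t}v=d^{-1}\kappa^2\big(\Delta_h\psi+(d-2)\nabla\sigma\cdot\nabla\psi\big)\ge\kappa^2 .
\]
So Assumption \ref{as:neg} holds with constants depending only on $h$. We take $\varepsilon$ from Proposition \ref{prop:solve}.

By the covariance of the conformal Laplacian,
\[
\tilde P_j:=\kappa^{(d+2)/2}P_j\,\kappa^{-(d-2)/2}=\Delta_{h_t}+\tilde b_j\cdot\nabla+\tilde V_j,\qquad\tilde b_j=\kappa^2b_j .
\]
We have $|\tilde b_j|_{h_t}\le\varepsilon\kappa$, and \eqref{eq:sigma} gives $|\tilde V_j|+|\dv_{h_t}\tilde b_j|\le M\kappa$ with $M$ independent of $t$. Thus Proposition \ref{prop:solve} applies with $\tau$ and $C$ independent of $t$.

\emph{Step 2: finite order.} We claim that there is $N$ such that
\begin{equation}\label{eq:kill}
\langle k_2,F\rangle=0
\end{equation}
for every $F\in C^\infty(\R^d\times\R^d)$ that solves $P_1F=0$, vanishes for $y$ outside a compact subset of $O$, and is $O(|x-y|^N)$ at the diagonal. Below, $C_F$ may depend on $F$ and $N$ but not on $t$. The positive constants $\gamma,\gamma',C_0,C_1$ are independent of $F$, $N$ and $t$.

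Apply Proposition \ref{prop:solve} to $\tilde F=\kappa(x)^{(d-2)/2}\kappa(y)^{(d+2)/2}F$. If $\tilde U$ is the solution, then $U=(\kappa(x)\kappa(y))^{-(d-2)/2}\tilde U$ solves $P_1U=0$, $P_2U=F$. So \eqref{eq:prim} gives
\begin{equation}\label{eq:pair}
\langle k_2,F\rangle=\langle q,U|_{x=y}\rangle+\langle k_3,U\rangle .
\end{equation}
Let $r$ be the $h_t$-distance. By \eqref{eq:slow}, $|x-y|\le C\kappa(y)(1+r)^3$. Volumes of $h_t$-balls grow at most exponentially, and $\kappa\le e^{-\gamma t}$ on $O$ with $\gamma=2(s_2-s_1)$. Hence, for $2N\ge d+2$,
\[
\norm{e^{-\ph}\tilde U}^2\le C_F\int_O\kappa^{2N-2-d}\,dy\le C_F\,e^{-\gamma(2N-2-d)t}.
\]

On a fixed neighbourhood of $\supp q\cup B_0$ we have $\kappa^{-1}\le Ce^{C_0t}$. So $\ph$ is bounded uniformly in $t$ on the set where $y$ is near $\supp q$ and $|x-y|\le e^{-C_0t}$. On this set $|\partial^\alpha F|\le C_Fe^{-C_0(N-|\alpha|)t}$. On a fixed neighbourhood of $B_0\times B_0$, the functions $\sigma$ and $\ph$ are bounded uniformly in $t$, and $F=0$.

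Now apply interior estimates for $(P_1+P_2)U=F$ on balls of radius comparable to $e^{-C_0t}$. As $q$ and $k_3$ have finite order, the right side of \eqref{eq:pair} is at most $C_Fe^{(C_1-\gamma'N)t}$. Taking $N>C_1/\gamma'$ and letting $t\to\infty$ proves \eqref{eq:kill}.

\emph{Step 3: the transfer operator.} Let $\mathcal H=\{u\in C^\infty(\R^d):P_1u=0\}$. For $u\in\mathcal H$ define $Tu\in\mathcal E'(X)$ by $\langle Tu,f\rangle=\langle k_2,u\otimes f\rangle$. Testing \eqref{eq:prim} with $u\otimes f$ gives
\begin{equation}\label{eq:T}
P_2^tTu=qu\quad\text{in }O .
\end{equation}
By a theorem of Malgrange \cite{Mal}, an elliptic operator whose transpose has the unique continuation property maps $C^\infty(\R^d)$ onto itself. Hence every compactly supported distribution annihilating $\mathcal H$ has the form $P_1^tw$ with $w\in\mathcal E'(\R^d)$. If it is supported at one point, then so is $w$ by unique continuation, and the order of $w$ is lower by two.

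It follows that the $n$-jets of elements of $\mathcal H$ at a point are exactly the jets that solve the equation up to order $n-2$. Such jets are freely parametrized by the trace-free symmetric parts $\nabla_0^lu$, $0\le l\le n$, of the $h$-covariant derivatives.

Near a point of $O$, choose finitely many $u_i\in\mathcal H$ whose $N$-jets form a basis of these jets at each nearby point $y$. Write the $N$-jet of $u\in\mathcal H$ at $y$ as that of $\sum a_i(y)u_i$. Then \eqref{eq:kill} applies to $F=f(y)\big(u(x)-\sum a_i(y)u_i(x)\big)$ and gives $Tu=\sum a_i\,Tu_i$. Therefore
\[
Tu=\sum_{l=0}^NT_l\cdot\nabla_0^lu\quad\text{in }O,
\]
with trace-free symmetric tensor distributions $T_l$. They are unique, hence defined on all of $O$, and they vanish near $\partial X$.

\emph{Step 4: the coefficients vanish.} Suppose not, and let $n$ be the largest index with $T_n\ne0$. We identify functions with distributions by the volume of $h$, and use $P_1u=0$ to eliminate $\Delta_hu$. The coefficient of $\nabla_0^{n+1}u$ in \eqref{eq:T} then shows that the trace-free symmetric part of
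\[
2\nabla T_n-(b_1+b_2)\otimes T_n
\]
vanishes. This is a twisted conformal Killing equation. Unique continuation for such equations is known (cf.\ \cite{DS,GPSU}), and we include a short proof.

On the bundle of orthonormal pairs $(e_1,e_2)$, put $\xi=e_1+ie_2$ and $w=T_n(\xi,\dots,\xi)$. The function $w$ determines $T_n$. Let $H=H_1+iH_2$, where $H_i$ is the horizontal lift of $e_i$. The equation reads
\[
2Hw=h(b_1+b_2,\xi)\,w .
\]
For a real covector $\eta\ne0$ we have $\eta(\xi)\ne0$ on a dense set of pairs. So the system for $T_n$ has injective symbol, and $T_n$ is smooth.

The fields $H_i$ are divergence free. For $H_\lambda=e^{\lambda\psi}He^{-\lambda\psi}$ we find
\[
[H_\lambda^*,H_\lambda]=2\lambda\big(\Hess\psi(e_1,e_1)+\Hess\psi(e_2,e_2)\big)-2i[H_1,H_2].
\]
The vertical field $[H_1,H_2]$ acts boundedly on polynomials of degree $n$ in $\xi$. Hence $\norm{H_\lambda w'}^2\ge(4\lambda-C)\norm{w'}^2$ for compactly supported $w'$ of this type. Take $w'=e^{\lambda\psi}\chi(\psi)w$, where $\chi=0$ near $(-\infty,s_2]$ and $\chi=1$ on $[s_3,\infty)$. Letting $\lambda\to\infty$ gives $w=0$ for $\psi>s_3$. Since $s_3>s_2$ is arbitrary, $T_n=0$, a contradiction.

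Thus $Tu=0$ and $qu=0$ in $O$ for all $u\in\mathcal H$. These $u$ have no common zero, so $q=0$ in $O$.
\end{proof}

To produce an identity \eqref{eq:prim} from the data we need a continuation result. Its proof is the classical method of common orthogonal bases, see \cite{Zer,OAI}. We write $B_\rho$, $\rho>0$, for the open ball of radius $\rho$ about a given point $z$.

\begin{prop}[Continuation from a cross]\label{prop:cross}
Let $E\subset\R^d$ be open and contain an open ball with $z$ on its boundary. Let $A'\Subset A$ be connected open sets with $A'\cap E\ne\emptyset$. Suppose that $P_1^tH=P_2^tH=0$ on
\[
\big((B_\rho\cap E)\times A\big)\cup\big(B_\rho\times(A\cap E)\big).
\]
Then for some $0<\eta<\rho$ there is a solution of both equations on $B_\eta\times A'$ that agrees with $H$ wherever both are defined.
\end{prop}
\begin{proof}
By ellipticity $H$ is smooth. All norms below are $L^2$ norms. Choose a ball $\omega_2\Subset A'\cap E$ and a connected open set $A''$ with $A'\Subset A''\Subset A$. Propagation of smallness gives $\alpha\in(0,1)$ such that solutions of $P_2^tv=0$ satisfy
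\[
\norm v_{A'}\le C\norm v_{\omega_2}^\alpha\norm v_{A''}^{1-\alpha}.
\]
Let $\Omega=B_{\rho/2}$, and take a ball $B(x_*,s)\subset E$ with $z$ on its boundary and $B(x_*,3s)\subset\Omega$. Put $\omega_1=B(x_*,s-\eta)$. Solutions of $P_1^tu=0$ satisfy the three-ball inequality
\[
\norm u_{B(x_*,s+\eta)}\le C\norm u_{\omega_1}^{1-\beta}\norm u_\Omega^\beta,\qquad\beta=\frac{\phi(s-2\eta)-\phi(s+\eta)}{\phi(s-2\eta)-\phi(2s)} .
\]
Here $\phi(s')=e^{-\lambda s'}$ with a large $\lambda$ independent of $\eta$. This follows from the standard Carleman estimate with weight $\phi(|x-x_*|)$ \cite[Ch.~VIII]{Hor63}. Fix $\eta$ so small that $\beta<\alpha$.

Restriction to $\omega_1$ is injective on the space of solutions in $L^2(\Omega)$, and it is bounded into every Sobolev space. So this space has an orthonormal basis $(u_j)$ that is orthogonal in $L^2(\omega_1)$, with norms $\gamma_j>0$ there that decay faster than every power of $j$. Put
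\[
v_j(y)=\gamma_j^{-2}\int_{\omega_1}H(x,y)\overline{u_j(x)}\,dx .
\]
Then $P_2^tv_j=0$ and $\norm{v_j}_{A''}\le C\gamma_j^{-1}$. For $y\in\omega_2$, the $v_j(y)$ are the coefficients of $H(\cdot,y)$ in $L^2(\Omega)$, so $\norm{v_j}_{\omega_2}\le C$. Hence
\[
\norm{u_j}_{B_\eta}\norm{v_j}_{A'}\le C\gamma_j^{\alpha-\beta}.
\]
The series $\sum u_j\otimes v_j$ therefore converges on $B_\eta\times A'$ to a solution, which equals $H$ on $B_\eta\times\omega_2$. Unique continuation in $y$ gives equality on $(B_\eta\cap E)\times A'$. Unique continuation in $x$ then gives it on $B_\eta\times(A'\cap E)$.
\end{proof}

\begin{prop}[Local uniqueness]\label{prop:local}
Let $E$ be one side of a smooth hypersurface through $z$. Suppose that distributions $c$ near $(z,z)$ and $q$ near $z$ satisfy $P_1^tP_2^tc=q\delta$ and
\[
c=0\ \text{ on }E\times E,\qquad P_1^tc=0\ \text{ for }x\in E,\qquad P_2^tc=0\ \text{ for }y\in E .
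\]
Then $q=0$ near $z$.
\end{prop}
\begin{proof}
\emph{Step 1: normalization.} We may multiply $P_j$ on either side by nowhere vanishing smooth functions, since this only multiplies $c$ and $q$ by such functions. In particular we may change $h$ conformally. A conformal factor that increases fast enough towards $E$ makes the complement of $E$ strictly convex at $z$.

Pass to normal coordinates at $z$, then translate and dilate them and rescale the metric. In this way we arrange that $|z|=1$, that $h_{ik}=\delta_{ik}+O(|x-z|^2)$, and that all $x\ne z$ near $z$ with $|x|\ge1$ belong to $E$. Cut off $h_{ik}-\delta_{ik}$ outside a small ball about $z$. The resulting metric on $\R^d$ is $C^1$-close to the Euclidean one, so Proposition \ref{prop:supp} provides $\varepsilon(h)$.

Conjugating $P_j$ by the exponential of a complex linear function gives $b_j(z)=0$. Cutting off $b_j$ and $V_j$ outside a still smaller ball gives operators on $\R^d$ with $|b_j|\le\varepsilon(h)$. Choose $\rho<1/6$ so small that on $B=B_{6\rho}$ the cutoffs change nothing, all the above properties hold, and the Dirichlet problems for $P_j$ are uniquely solvable. Replace $E$ by $E\cap B$.

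\emph{Step 2: a mixed kernel.} We seek $W$ with
\begin{equation}\label{eq:W}
P_1^tW=0,\qquad P_2^t(c-W)=0 .
\end{equation}
Set $W=c$ on $E\times B$ and $W=0$ on $B\times E$. By hypothesis this is consistent and solves \eqref{eq:W}.

Let $A=\{2\rho<|x-z|<5\rho\}$ and $A'=\{\frac52\rho<|x-z|<\frac92\rho\}$. Take $\chi\in C_c^\infty(B\setminus\overline{B_\rho})$ with $\chi=1$ on $A$, and let $G$ be the Dirichlet inverse of $P_2$ on $B$. Define $W_0$ on $B_\rho\times A$ by
\[
\langle W_0,f_1\otimes f_2\rangle=\langle P_2^tc,f_1\otimes\chi Gf_2\rangle .
\]
Then $W_0$ solves \eqref{eq:W}, because $B_\rho\times\supp\chi$ misses the diagonal. Proposition \ref{prop:cross}, applied to $W-W_0$, extends $W$ as a solution of \eqref{eq:W} to $B_\eta\times A'$.

Exchanging the two variables, and $W$ with $c-W$, extends it also to $A'\times B_\eta$, after decreasing $\eta$. These two new sets are disjoint. So \eqref{eq:W} holds on
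\[
\mathcal O=(E\times B)\cup(B\times E)\cup(B_\eta\times A')\cup(A'\times B_\eta).
\]

\emph{Step 3: cutting off.} By compactness there is $s_0\in(0,1)$ with $\overline{B_{4\rho}}\cap\{\psi\ge s_0\}\subset E\cup B_\eta$. Let $\mathcal A=\overline{B_{4\rho}}\setminus B_{3\rho}$. Then $\mathcal O$ contains the compact set
\[
\mathcal K=\big\{(x,y)\in(\mathcal A\times\overline{B_{4\rho}})\cup(\overline{B_{4\rho}}\times\mathcal A):\ \max(\psi(x),\psi(y))\ge s_0\big\}.
\]
Multiply $W$ by a function in $C_c^\infty(\mathcal O)$ that equals one near $\mathcal K$. Take $\chi_0\in C_c^\infty(B_{4\rho})$ equal to one on $B_{3\rho}$, and set
\[
k_1=\chi_0(x)\chi_0(y)P_2^t(c-W),\qquad k_2=\chi_0(x)\chi_0(y)P_1^tW .
\]
Then $P_1^tk_1+P_2^tk_2=\chi_0^2q\delta+k_3$, where $k_3$ consists of commutators with $\chi_0$. These are supported where $x\in\mathcal A$ or $y\in\mathcal A$, and they vanish near $\mathcal K$ by \eqref{eq:W}. So $k_3$ is supported in $\{\psi\le s_0\}\times\{\psi\le s_0\}$. Proposition \ref{prop:supp} gives $\supp(\chi_0^2q)\subset\{\psi\le s_0\}$, and this set does not contain $z$.
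\end{proof}

We can now prove the main result.

\begin{thm}[Uniqueness]\label{thm:main}
Let $d\ge2$, let $\D$ be connected and let $\M\subset\D$ be nonempty and open. Under Assumption \ref{as:back}, any admissible $q_1,q_2$ with $\mathcal C(q_1)=\mathcal C(q_2)$ satisfy
\[
q_1=q_2 .
\]
More generally, for operators $P_j,R_j$ as in Section \ref{sec:fwd}, an admissible $q$ with $c_q=0$ on $\M\times\M$ is zero.
\end{thm}
\begin{proof}
By linearity it suffices to prove the second statement, and we may take $\M$ connected. By Proposition \ref{prop:cov}, $q=0$ on $\M$. Let $E$ be the component of $\D\setminus\supp q$ that contains $\M$. On the connected set $E\times E$ we have $(P_1^t+P_2^t)c_q=0$, so $c_q$ vanishes there by unique continuation.

If $q\ne0$, then $E$ has boundary points in $\D$, and all of them belong to $\supp q$. Take a point of $E$ close to one of them, and the largest coordinate ball about it that lies in $E$. This ball touches $\supp q$ at a point $z$. Propositions \ref{prop:cov} and \ref{prop:local} give $q=0$ near $z$, a contradiction.
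\end{proof}

\begin{rem}[On the hypotheses]
The sources may form sheets or points, touch the walls, extend to infinity, or enclose an obstacle or the array. Even for a uniform flow, this removes the boundedness, compact support and connectedness assumptions of \cite{HRS}. The condition $d\ge2$ is necessary: for $d=1$, the data contain at most four linear functionals of a source supported in an interval disjoint from $\M$. For general correlated sources uniqueness fails, as shown in \cite{HRS}.
\end{rem}

\section{Consequences}\label{sec:cons}
\subsection{Reconstruction methods}
Let the source region $\Omega$ and $\M$ have disjoint compact closures in $\D$. The kernel of $\G$ is smooth off the diagonal, so $\mathcal C$ is bounded from $L^2(\Omega)$ to the Hilbert--Schmidt operators on $L^2(\M)$. In \cite{HRS}, Covariance Matrix Fitting is identified with the least squares problem for $\mathcal C$, and DAMAS with its normal equation. By Theorem \ref{thm:main}, $\ker\mathcal C^*\mathcal C=\ker\mathcal C=\{0\}$. Hence for exact data both problems have a unique solution in $L^2(\Omega)$, in every background satisfying Assumption \ref{as:back}.

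\subsection{Products of solutions}
The next statement removes analyticity and self-adjointness from the completeness theorem of \cite{BLU}.

\begin{cor}[Completeness of products]
Let $(Y,h)$ be a compact connected smooth manifold of dimension $d\ge2$ with boundary, and let $\Sigma\subset\partial Y$ be nonempty and open. Let $P_1,P_2$ be operators \eqref{eq:P}, smooth up to the boundary, whose Dirichlet problems are uniquely solvable. Suppose that $q\in L^1(Y)$ satisfies $\int_Yqu_1u_2=0$ for all $u_j\in C^\infty(Y)$ with $P_ju_j=0$ and $\supp(u_j|_{\partial Y})\subset\Sigma$. Then $q=0$.
\end{cor}
\begin{proof}
Extend the coefficients smoothly, and enlarge $Y$ by a smooth bump over a compact part of $\Sigma$. For a small bump the Dirichlet problems remain uniquely solvable, since the new manifold is the image of $Y$ under a diffeomorphism close to the identity. Let $\D$ be its interior, $R_j$ the Dirichlet inverses and $\M$ the added open set. For $f\in C_c^\infty(\M)$, the function $R_jf|_Y$ is one of the $u_j$. The extension of $q$ by zero is admissible, so Theorem \ref{thm:main} applies.
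\end{proof}

\section{Conclusions and outlook}\label{sec:concl}
Single-frequency correlations on any open set determine an uncorrelated source in every known smooth subsonic background. For scalar models, this settles the question on waveguides, obstacles and inhomogeneous media raised in \cite{HRS}.

The remaining restriction on the coefficients is smoothness inside the fluid. Unique continuation holds for Lipschitz principal coefficients, so one may hope for uniqueness in that class. Our proof uses curvature bounds and does not reach it. We also prove no stability estimate, and we do not treat multipole sources or the full linearized Euler system.

\appendix
\section{Proofs of auxiliary statements}\label{app}
We prove Proposition \ref{prop:solve}. Constants depend only on $d$ and $(M_l)$ unless stated otherwise, and in particular not on $\tau\ge1$. We write $f=O^*(f')$ if $|f|\le Ce^{Cr}f'$. Unless an argument is shown, $\kappa=\kappa(y)$. Put
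\begin{gather*}
\theta=r^2/2,\qquad\ph=\tau e^\theta,\qquad a=r^2\ph^2=|\nabla_1\ph|^2=|\nabla_2\ph|^2,\qquad m=(1+r^2)\ph,\\
\rho_j=\Delta_j\theta-d,\qquad\eta=\rho_1-\rho_2,\qquad\mathcal X=\nabla_1\theta\cdot\nabla_1-\nabla_2\theta\cdot\nabla_2 .
\end{gather*}
The Hessian of $\ph$ on $X\times X$ is $\ph''=\ph(\theta''+d\theta\otimes d\theta)$, with blocks $\ph_{ij}$. Parallel transport from $y$ to $x$ is $\mathcal P$, and $\perp$ denotes the component orthogonal to the connecting geodesic.

\begin{lem}[The distance function]\label{lem:dist}
\begin{enumerate}
\item[(a)] All covariant derivatives of $\theta$ are $O^*(1)$, and $|\xi|^2\le\theta_{jj}(\xi,\xi)\le C(1+r)|\xi|^2$.
\item[(b)] $|\rho_j|+|\nabla\rho_j|=O^*(\kappa r)$, $\ \nabla^2\rho_j=O^*(\kappa)$, and $(\Delta_1-\Delta_2)\eta+2\mathcal X\eta+\eta^2=O^*(\kappa^2r^2)$.
\item[(c)] For $\xi=(\xi_1,\xi_2)$ we have $\ph''(\xi,\xi)\ge c\tau\big(|\xi_1-\mathcal P\xi_2|^2+\kappa^2r^2|\xi_1^\perp|^2\big)$.
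\end{enumerate}
\end{lem}
\begin{proof}
(a) The curvature and its derivatives are bounded. Gronwall's inequality for the variational equations of the geodesic flow bounds the derivatives of $(y,w)\mapsto(\exp_yw,y)$ by $Ce^{C|w|}$. Since $\exp_y$ is a diffeomorphism whose differential does not decrease lengths, the inverse map obeys bounds of the same kind. Now use $\theta=|w|^2/2$. The bounds on $\theta_{jj}$ are the Hessian comparison theorem.

(b) Fix a point $y_0$, put $\kappa_0=\kappa(y_0)$ and multiply the metric by $\kappa_0$. The new distance is $\hat r=\kappa_0^{1/2}r$, while $\rho_j$, $\eta$ and $\mathcal X$ are unchanged. On a ball of fixed radius about $y_0$, the new metric has uniformly bounded curvature with all derivatives. In its normal coordinates, with $w=x-y$, we therefore have uniformly
\[
\rho_j=-\tfrac13\mathrm{Ric}_y(w,w)+O(|w|^3),\qquad j=1,2,
\]
and the expansion may be differentiated. So $\eta$ vanishes to third order at $w=0$. In the coordinates $(w,y)$, the coefficients of $\partial_w^2$ in $\Delta_1-\Delta_2$ are $O(|w|)$. Hence this operator lowers the order of vanishing by at most one. The field $\mathcal X=O(|w|)\partial_y+O(|w|^2)\partial_w$ raises it by one. Scaling back, we obtain for $\hat r\le c$ at $y=y_0$
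\[
\nabla^l\rho_j=O(\kappa r^{2-l})\ \ (l\le2),\qquad(\Delta_1-\Delta_2)\eta=O(\kappa^2r^2),\qquad|\mathcal X\eta|+\eta^2=O(\kappa^2r^4).
\]
For $\hat r\ge c$ we have $\kappa r^2\ge c^2$, and (b) follows from (a).

(c) Let $J$ be the Jacobi field along the geodesic $\gamma:[0,1]\to X$ from $y$ to $x$ with end values $\xi_2,\xi_1$. The second variation formula gives
\[
\theta''(\xi,\xi)\ge\int_0^1|J'|^2+\kappa(\gamma)^2r^2|J^\perp|^2 .
\]
Use $\int|J'|^2\ge|\xi_1-\mathcal P\xi_2|^2$ and $|\xi_1^\perp|^2\le2\int(|J^\perp|^2+|J'|^2)$, together with \eqref{eq:slow} and $\ph\ge c\tau(1+r)^4$.
\end{proof}

Let $A_j=e^\ph\Delta_je^{-\ph}=S_j-N_j$, where
\[
S_j=\Delta_j+a,\qquad N_j=2\nabla_j\ph\cdot\nabla_j+\Delta_j\ph .
\]
Then $S_j$ is symmetric, $N_j$ is skew-symmetric, and $A_j^*=S_j+N_j$. We write $(\cdot,\cdot)$ for the $L^2$ product.

\begin{lem}[A priori estimate]\label{lem:est}
For $\tau\ge\tau_0$ and $K=(K_1,K_2)\in C_c^\infty(X\times X)^2$,
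\[
\int(\kappa(x)+\kappa(y))^2\big(|\nabla K|^2+(a+\ph)|K|^2\big)\le CI,\qquad I:=\norm{A_1K_1+A_2K_2}^2+\norm{A_2^*K_1-A_1^*K_2}^2 .
\]
\end{lem}
\begin{proof}
The operators are real, so we may take $K$ real. Put
\begin{gather*}
K_0=K_1+K_2,\qquad\Gamma=(\nabla_1K_1,\nabla_2K_2),\qquad\mathcal S=\sum_{i,j=1,2}\norm{A_i^*K_j}^2,\\
I_0=\mathcal S+\int\ph''(\Gamma,\Gamma)+m|\nabla K_0|^2+m(a+m)K_0^2,\qquad I_1=\int\kappa^2\big(|\nabla K|^2+(a+\ph)|K|^2\big).
\end{gather*}
We will show that
\begin{equation}\label{eq:two}
I_0\le CI+C\tau^{-1/2}(I_0+I_1),\qquad I_1\le CI_0 .
\end{equation}
This gives $I_1\le CI$ for large $\tau$. The bound with $\kappa(x)$ follows by symmetry.

\emph{Step 1: an identity.} Expanding the squares gives
\[
I=\mathcal S+\sum_{i,j}([A_i^*,A_j]K_j,K_i).
\]
Note that $\nabla_j\ph\cdot\nabla_ja=2am$. Integration by parts yields the usual Carleman identity
\begin{equation}\label{eq:carl}
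([A_j^*,A_j]W,W)=-4(S_jW,N_jW)=\int8\ph_{jj}(\nabla_jW,\nabla_jW)+(8am-2\Delta_j^2\ph)W^2 .
\end{equation}
The symmetric and skew parts of $[A_1,A_2]=0$ show that $[A_1^*,A_2]=2[S_1,S_2]+2[N_1,S_2]$. Here
\begin{gather*}
[S_1,S_2]=[\Delta_1-\Delta_2,a]=2m(N_1-N_2),\qquad N_1-N_2=\ph(2\mathcal X+\eta),\\
[N_1,S_2]=4am-4\ph_{12}(\nabla_1,\nabla_2)-2\nabla_1\Delta_2\ph\cdot\nabla_1-2\nabla_2\Delta_1\ph\cdot\nabla_2-\Delta_1\Delta_2\ph .
\end{gather*}
Let $\mathcal Y=\nabla_2\Delta_1\ph\cdot\nabla_2-\nabla_1\Delta_2\ph\cdot\nabla_1$. Integrating the $\ph_{12}$ term by parts in $x$, we get
\begin{align*}
([A_1^*,A_2]K_2,K_1)={}&\int8\ph_{12}(\nabla_1K_1,\nabla_2K_2)+(8am-2\Delta_1\Delta_2\ph)K_1K_2\\
&+4\big((\mathcal Y+m(N_1-N_2))K_2,K_1\big).
\end{align*}
The field $\mathcal Y$ is divergence free, and $2m(N_1-N_2)$ is a commutator of symmetric operators. So both are skew, and $K_1$ may be replaced by $K_0$ in the last term. Summing up,
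\begin{equation}\label{eq:id}
I=\mathcal S+\int\Big(8\ph''(\Gamma,\Gamma)+8amK_0^2-2\sum_{i,j}\Delta_i\Delta_j\ph\,K_iK_j\Big)+8\big((\mathcal Y+m(N_1-N_2))K_2,K_0\big).
\end{equation}

\emph{Step 2: the first inequality in \eqref{eq:two}.} Put
\[
f=A_1K_1+A_2K_2,\qquad w=A_1^*K_1+A_2^*K_2 .
\]
Call a term \emph{negligible} if it is at most $C\tau^{-1/2}(I+I_0+I_1)$ in modulus, and write $\equiv$ for equality up to such terms. Since $e^{Cr}\ph^{-1/2}\le C'\tau^{-1/2}$, the Cauchy--Schwarz inequality shows that the integrals of
\begin{gather*}
O^*(\ph+r^2\ph^2)K_0^2,\qquad O^*(\kappa\ph)K_0K_2,\qquad O^*(\kappa r\ph)K_0|\nabla K_2|,\\
O^*(\kappa^2r^2\ph)K_2^2,\qquad O^*(1)K_0(w-f)
\end{gather*}
are negligible. We have $(\Delta_1-\Delta_2)\ph=\ph\eta$ and
\[
\sum_{i,j}\Delta_i\Delta_j\ph\,K_iK_j=\Delta_1^2\ph\,K_0^2-2\Delta_1(\ph\eta)K_0K_2+\ph\big((\Delta_1-\Delta_2)\eta+2\mathcal X\eta+\eta^2\big)K_2^2 .
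\]
By Lemma \ref{lem:dist}, this contributes only negligible terms. From $\Delta_j\ph=\ph(d+2\theta+\rho_j)$ we obtain
\[
\mathcal Y=-\tfrac12(d+2+2\theta)(N_1-N_2)+O^*(\kappa\ph)+O^*(\kappa r\ph)\cdot\nabla .
\]
Since $2N_j=A_j^*-A_j$, we also have $(N_1-N_2)K_2=N_1K_0-\frac12(w-f)$. Hence, for any smooth function $\nu$,
\[
(\nu(N_1-N_2)K_2,K_0)=-\int\nabla_1\ph\cdot\nabla_1\nu\,K_0^2-\tfrac12(\nu K_0,w-f).
\]
For $\nu=d+2+2\theta$ both terms are negligible, and for $\nu=m$ the first one is. So \eqref{eq:id} becomes
\[
I\equiv\mathcal S+8\int\ph''(\Gamma,\Gamma)+8\int amK_0^2-4(mK_0,w-f).
\]
Write
\[
w=\tfrac12(A_1^*+A_2^*)K_0+w_-,\qquad w_-=\tfrac12(A_1^*-A_2^*)(K_1-K_2),\qquad\norm{w_-}^2\le\mathcal S .
\]
Integration by parts gives $-(mK_0,A_j^*K_0)\equiv\int m(|\nabla_jK_0|^2-aK_0^2)$. Therefore
\begin{equation}\label{eq:id2}
I\equiv\mathcal S+8\int\ph''(\Gamma,\Gamma)+\mathcal Q-4(mK_0,w_--f),\qquad\mathcal Q=2\sum_{j=1,2}\int m\big(|\nabla_jK_0|^2+aK_0^2\big).
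\end{equation}
Expanding $\int m|\nabla_jK_0+K_0\nabla_j\ph|^2\ge0$, we find
\begin{equation}\label{eq:unc}
\int m\big(|\nabla_jK_0|^2+aK_0^2\big)\ge\int\dv_j(m\nabla_j\ph)K_0^2\ge d\int m\ph K_0^2\equiv d\norm{mK_0}^2 .
\end{equation}
As $d\ge2$, this gives $\mathcal Q\ge8\norm{mK_0}^2$ up to negligible terms. On the other hand,
\[
4|(mK_0,w_--f)|\le7\norm{mK_0}^2+\tfrac23\mathcal S+4I .
\]
So \eqref{eq:id2} yields $5I\ge\frac13\mathcal S+8\int\ph''(\Gamma,\Gamma)+\frac18\mathcal Q$ up to negligible terms. This proves the first inequality in \eqref{eq:two}.

\emph{Step 3: the second inequality in \eqref{eq:two}.} The vector $\Gamma'=(-\nabla_1K_2,\nabla_2K_2)$ differs from $\Gamma$ by $(\nabla_1K_0,0)$. Since $\ph''\ge0$ and $\ph_{11}\le Cm$, we get $\int\ph''(\Gamma',\Gamma')\le CI_0$. By Lemma \ref{lem:dist}(c),
\begin{equation}\label{eq:gain}
\tau\int|\nabla_1K_2+\mathcal P\nabla_2K_2|^2+\tau\int\kappa^2r^2|\nabla_1^\perp K_2|^2\le CI_0 .
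\end{equation}
The vector field $\mathcal V=(\mathcal Pv(y),v(y))$ annihilates $r$. For $r\le1$, the derivative of $\mathcal P$ in $x$ is bounded by $Cr$ times the curvature along the geodesic, hence by $C\kappa r$. So $\dv\mathcal V\ge\kappa^2/2$ on $\{r\le r_0\}$ for a fixed $r_0>0$. Integrating $\dv(K_2^2\mathcal V)$ over this set and using \eqref{eq:gain}, we obtain the Hardy inequality
\begin{equation}\label{eq:hardy}
\tau\int_{r\le r_0}\kappa^2K_2^2\le CI_0 .
\end{equation}

Next fix $y$. We claim that every real $W\in C_c^\infty(X)$ satisfies
\begin{equation}\label{eq:scalar}
\int\mathcal W\le C\Big(\norm{A_1^*W}^2+\tau\int r^2|\nabla^\perp W|^2+\tau\int_{r\le r_0}W^2\Big),\qquad\mathcal W:=|\nabla W|^2+(a+\ph)W^2,
\end{equation}
where all derivatives and integrals are in $x$. Let
\[
\lambda=1+r^2\ph,\qquad\zeta=\lambda^{-1}\nabla\theta,\qquad\omega=\frac{1+r^2}\lambda\le\frac1{1+\tau r^2}+\frac1\tau .
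\]
Then $|\zeta|\le1$, $|\nabla\zeta|\le C\omega$, $|\zeta\cdot\nabla a|\le2\omega a$ and $|\zeta||\Delta\ph|\le C\omega\sqrt a$. Moreover,
\[
(\nabla\ph\cdot\nabla W)(\zeta\cdot\nabla W)=(1-\lambda^{-1})|\partial_rW|^2 .
\]
Pairing $A_1^*W$ with $\zeta\cdot\nabla W$ and with $W$ therefore gives
\[
\norm{\partial_rW}^2\le\norm{A_1^*W}\norm{\nabla W}+C\int\omega\mathcal W,\qquad\int aW^2\le\norm{\nabla W}^2+\norm{A_1^*W}\norm W .
\]
We also have $\ph\le a$ where $\tau r^2\ge1$. For a large constant $k\ge1$ and large $\tau$, the integral of $\omega\mathcal W$ over $\{\tau r^2\ge k\}$ can be absorbed, and we get
\[
\int\mathcal W\le C\Big(\norm{A_1^*W}^2+\int_{\tau r^2\ge k}|\nabla^\perp W|^2+\int_{\tau r^2\le k}\mathcal W\Big).
\]
On $\{\tau r^2\le2k\}$ we have $a+\ph\le C\tau$. Pair $A_1^*W$ with $\chi(\tau r^2)^2W$, where $\chi=1$ on $[0,k]$ and $\chi=0$ on $[2k,\infty)$. This bounds the last integral by $C\norm{A_1^*W}^2+C\tau\int_{\tau r^2\le2k}W^2$, which proves \eqref{eq:scalar} for large $\tau$.

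Apply \eqref{eq:scalar} to $K_2(\cdot,y)$, multiply by $\kappa(y)^2$ and integrate in $y$. By \eqref{eq:gain} and \eqref{eq:hardy},
\[
\int\kappa^2\big(|\nabla_1K_2|^2+(a+\ph)K_2^2\big)\le CI_0 .
\]
The first term of \eqref{eq:gain} then controls $\kappa\nabla_2K_2$, and $K_1=K_0-K_2$. Thus $I_1\le CI_0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:solve} (Weighted solvability)]
The operators $D_j=e^{-\ph}P_je^\ph$ commute. Both $(D_j-A_j^*)W$ and $(D_j^*-A_j)W$ are bounded pointwise by
\[
(\kappa(x)+\kappa(y))\big(\varepsilon|\nabla W|+\varepsilon\sqrt a\,|W|+M|W|\big).
\]
Choose first $\varepsilon$ small and then $\tau$ large in terms of $M$. Since $\ph\ge\tau$, Lemma \ref{lem:est} absorbs these terms and gives
\[
\norm{\kappa K}^2\le C\big(\norm{D_1^*K_1+D_2^*K_2}^2+\norm{D_2K_1-D_1K_2}^2\big),\qquad K\in C_c^\infty(X\times X)^2 .
\]
Put $F'=e^{-\ph}F$, so that $D_1F'=0$. By the Hahn--Banach and Riesz theorems there are $U',Z\in L^2$ with $\norm{U'}\le C\norm{F'/\kappa}$ and
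\[
D_1U'+D_2^*Z=0,\qquad D_2U'-D_1^*Z=F' .
\]
Applying $D_2$ to the first equation and $D_1$ to the second yields $(D_1D_1^*+D_2D_2^*)Z=0$. In particular $Z$ is smooth. We show that $Z=0$. Then $U=e^\ph U'$ is the required solution, and it is smooth because $(P_1+P_2)U=F$.

By \eqref{eq:carl}, $\ph_{jj}\ge\ph$, and the argument of \eqref{eq:unc} with $\ph$ in place of $m$, we have for large $\tau$
\[
\sum_j\norm{D_j^*W}^2\ge c\int\ph|\nabla W|^2+\ph(a+\ph)|W|^2,\qquad W\in C_c^\infty(X\times X).
\]
The lower order terms have again been absorbed. From now on $\tau$ is fixed, and constants may depend on it. With $\mu^2=a+m$, the right side dominates $c\norm{\mu^{4/3}W}^2$. The first and zeroth order coefficients of $D_j^*$ are $O(\mu)$ and $O(\mu^2)$.

Let $\zeta$ be a product of radial cutoffs at scale $\nu$ in $x$ and in $y$, about a fixed point of $X$. Then $0\le\zeta\le1$, $\zeta\to1$ as $\nu\to\infty$, and $|\nabla\zeta|+|\Delta_j\zeta|\le C/\nu$. Set
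\[
\mathcal Z=\sum_j\norm{D_j^*(\zeta^4Z)}^2,\qquad\mathcal R=\sum_j\norm{\zeta^4D_j^*Z}^2 .
\]
Testing the equation for $Z$ with $\zeta^8Z$ gives
\[
\mathcal Z=\sum_j\Big(\norm{[D_j^*,\zeta^4]Z}^2-2\,\mathrm{Re}\big(D_j^*Z,|\nabla_j\zeta^4|^2Z\big)\Big).
\]
Since also $\mathcal R\le2\mathcal Z+2\sum_j\norm{[D_j^*,\zeta^4]Z}^2$, it follows that
\[
\mathcal Z+\mathcal R\le C\nu^{-2}\big(\mathcal R+\norm{\zeta^3\nabla Z}^2+\norm{\zeta^3\mu Z}^2+\norm Z^2\big).
\]
Pairing $D_j^*Z$ with $\zeta^6Z$ shows that
\[
\norm{\zeta^3\nabla Z}^2\le C\big(\mathcal R+\norm{\zeta^3\mu Z}^2+\norm Z^2\big).
\]
Finally, $\zeta^6\mu^2\le\zeta^8\mu^{8/3}+1$ gives $\norm{\zeta^3\mu Z}^2\le C\mathcal Z+\norm Z^2$. Hence $\mathcal Z\le C\nu^{-2}\norm Z^2$ for large $\nu$. As $\mathcal Z\ge c\norm{\zeta^4Z}^2$, letting $\nu\to\infty$ gives $Z=0$.
\end{proof}

\end{document}
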